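\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ETIM}{\mathrm{ETIM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\slope}{\operatorname{sl}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\eps}{\varepsilon}

\title{The Undecidability of Isomorphism for Affine Varieties,\\ Modules, and Metabelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bl\"aser, Dutta, and Okyay (2026) show that linear equations in invertible matrices over an infinite field are easy to solve, whereas linear equations in real matrices of determinant one can simulate arbitrary polynomial systems. Over a polynomial ring, the determinant of an invertible matrix is forced to be constant. We use this to carry their method of simulation over to isomorphism problems.

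Our main result is that isomorphism of algebraic varieties is undecidable, which answers a question of Totaro and Poonen. This holds over every field, for smooth affine rational varieties, and with one of the two varieties fixed. It follows that isomorphism of finitely generated commutative rings is undecidable. The proof stores the unknowns of a linear system in $2\times2$-matrices from a quaternion division algebra. The determinant then prevents an unknown from depending on a chosen variable, which suffices to implement the zero tests of a counter machine. The same gadget shows that isomorphism is undecidable for finitely generated modules over $\Z[x_1,\dots,x_4]$ and for finitely presented metabelian groups.
\end{abstract}

\section{Introduction}

A basic question about any class of finitely presented objects is whether one can tell when two presentations describe the same object. For finitely generated commutative rings, Gr\"obner bases solve the word problem, and they also decide whether a given homomorphism is an isomorphism. They do not tell us whether an isomorphism \emph{exists}. In geometric terms, we are given two systems of polynomial equations, say over $\overline{\Q}$, and ask whether they define isomorphic varieties. Poonen \cite{Poo14} lists this as an open problem and attributes to Totaro the question whether it is undecidable. Two close relatives are the isomorphism problems for modules over polynomial rings and for finitely generated metabelian groups, that is, groups with abelian commutator subgroup \cite{BCR94,BMO12}.

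We approach these problems through matrix equations. For a commutative ring $B$, let $\ETIM_B$ be the problem of deciding whether a given system of equations
\begin{equation}\label{eq:etim}
  U X_i = X_j V,
\end{equation}
with known matrices $U,V$ over $B$, has a solution in matrices $X_1,X_2,\dots$ that are invertible over $B$. Over the reals, this is the \emph{existential theory of invertible matrices} of Dubut \cite{Dub20}. It asks whether two diagrams of free modules are isomorphic.

\subsection{Previous results}

Bl\"aser, Dutta, and Okyay \cite{BDO26} show that the complexity of such systems is governed by the condition on the determinants. Over an infinite field, if there is an invertible solution, then a random solution is invertible. This gives an efficient algorithm, even for arbitrary linear constraints. If the determinants have to be equal to one, then the problem with arbitrary linear constraints is complete for the existential theory of the reals. Their reduction stores each unknown in a $2\times 2$-matrix whose shape is fixed by linear constraints. The determinant supplies the one nonlinear relation that is needed, and further linear constraints perform the additions.

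Isomorphism is known to be decidable under various finiteness assumptions. This includes finite-dimensional modules over finite fields and number fields \cite{CIK97}, rings whose additive group is finitely generated \cite{GS80}, and projective curves and smooth projective varieties of general type (see \cite{Poo14,Yas23}). The existence of an isomorphism of given degree is decidable as well \cite{Tru18}. On the negative side, Poonen \cite{Poo11} proves that one cannot decide whether a variety has an automorphism that maps a given point into a given subvariety. Kanel-Belov and Chilikov \cite{KC19} prove that embeddability of affine varieties is undecidable in characteristic zero. Neither result covers isomorphism.

Among solvable groups, isomorphism is decidable for finitely generated nilpotent groups \cite{GS80} and for polycyclic groups \cite{Seg90}. It is undecidable for finitely presented groups of derived length three \cite{BGS}. To the best of our knowledge, derived length two has remained open.

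\subsection{Our contributions}

We prove that isomorphism is undecidable for smooth affine varieties over every field, for finitely generated commutative rings, for finitely generated modules over polynomial rings, and for finitely presented metabelian groups. In each case, one of the two objects can be fixed. We also show that $\ETIM_{\Z[x_1,x_2]}$ is undecidable.

Our reduction follows the plan of the determinant-one reduction in \cite{BDO26}, but it has to meet an additional requirement. The isomorphisms between two objects form a coset of a group, if there are any, so we need gadgets whose solution sets are cosets. This rules out a direct simulation of addition together with multiplication. We let the determinant enforce a different kind of condition, namely that \emph{a polynomial does not depend on a certain variable}. This condition defines a subgroup, yet it is not linear over the polynomial ring, and it is strong enough to simulate computation.

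Several ingredients have a history. Encoding counter machines by monomials is the technique behind Kharlampovich's solvable group with undecidable word problem \cite{Kha81}. Our gadget is a noncommutative version of the polynomial Pell equation used by Denef \cite{Den78}. Ojanguren and Sridharan \cite{OS71} exploit the scarcity of units in polynomial rings over division rings to construct nonfree projective modules. We connect our gadgets by congruences, which is a form of Milnor patching \cite{Mil71} for modules and of dilatation \cite{WW80} for group schemes.

\section{Preliminaries}

\subsection{Isomorphism problems}

Rings, modules, and groups are given by finite presentations. An affine variety is given by a presentation of its coordinate ring. All our instances have integer coefficients, so our statements make sense over an arbitrary field $k$, computable or not.

\subsection{Counter machines}

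A \emph{two-counter machine} has a finite set of states, one of which is the halting state $q_H$. Every other state carries one instruction of one of the following forms, where $i\in\{1,2\}$.
\begin{itemize}
\item $\inc(i,q')$: increase counter $i$ and go to $q'$.
\item $\dec(i,q',q'')$: if counter $i$ is positive, decrease it and go to $q'$; otherwise go to $q''$.
\end{itemize}
A \emph{configuration} $c=(q,a_1,a_2)$ consists of a state and two nonnegative counter values. We say that $c$ \emph{halts} if the computation started in $c$ reaches $q_H$.

\begin{theorem}[{Minsky \cite[Chapter 14]{Min67}}]\label{thm:minsky}
There is a two-counter machine for which it is undecidable whether a given configuration halts.
\end{theorem}

We fix such a machine. In all statements below, $c$ ranges over its configurations.

\subsection{Tools from commutative algebra}

We use two standard facts, see e.g.\ \cite[Chapter 2]{BLR90} and \cite[\S7]{Mat86}.

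\begin{proposition}\label{prop:ca}
Let $B$ be a Noetherian domain and $R=B[Y_1,\dots,Y_N]/(f_1,\dots,f_m)$. Let $\kappa$ range over the algebraically closed fields with a homomorphism $B\to\kappa$.
\begin{enumerate}
\item If $(\partial f_i/\partial Y_j)$ has rank $m$ at every common zero of the $f_i$ in every $\kappa^N$, then $R$ is smooth over $B$, and in particular flat.
\item If $R$ is flat over $B$ and the $f_i$ have a common zero in every $\kappa^N$, then $R$ is faithfully flat. In particular, $B\subseteq R$, and $bR\cap B=bB$ for all $b\in B$.
\end{enumerate}
\end{proposition}

\subsection{A tool from group theory}

Let $T$ be a finitely generated abelian group and $M$ a finitely generated module over the group ring $\Z T$. For a homomorphism $v:T\to\mathbb{R}$, we call $M$ \emph{$v$-finite} if it is finitely generated over the subring spanned by $\{\tau\in T: v(\tau)\ge0\}$.

\begin{theorem}[Bieri and Strebel \cite{BS80}]\label{thm:BS}
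\leavevmode
\begin{enumerate}
\item Suppose that $f\in\Z T$ annihilates $M$, that $v$ attains its minimum over the terms of $f$ at a single term, and that this term has coefficient $\pm1$. Then $M$ is $v$-finite.
\item If $M$ is $v$-finite or $(-v)$-finite for every $v\neq0$, then $M\rtimes T$ is finitely presented.
\end{enumerate}
\end{theorem}

\section{Overview of results and techniques}

All our results come from one construction, which we carry out in Sections~\ref{sec:linear} and~\ref{sec:gadget}.

\subsection{Varieties and commutative rings}

\begin{mainthm}[Theorem~\ref{thm:var} and Corollary~\ref{cor:var}]
For every field $k$, there is a smooth affine rational variety $V_0$ over $k$ such that it is undecidable whether a given smooth affine rational variety is isomorphic to $V_0$. Isomorphism of finitely generated commutative rings is undecidable, even for domains that are smooth over $\Z$.
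\end{mainthm}

\begin{proof}[Proof overview]
Halting can be expressed by a linear system $\sum_j g_j\ell_j=d$ over polynomials in $x_1,x_2$, in which some unknowns $g_j$ may depend on only one of the variables. Only the right-hand side $d$ depends on the input. We store each such unknown in a matrix of determinant one, so that multiplying matrices adds the stored values modulo a prime element $\pi$. The tuples of matrices that solve the system modulo $\pi$ form a variety $V_d$ over a three-dimensional base. It has a section over the base iff the machine halts. Multiplication by a section is an isomorphism $V_0\to V_d$. Conversely, the base can be recovered from the invertible functions on $V_d$, so every isomorphism carries the identity section of $V_0$ to a section of $V_d$.
\end{proof}

\subsection{Matrix equations and modules}

\begin{mainthm}[Corollary~\ref{cor:mod}]
Let $A=\Z$, or let $A=k[s]$ for a field $k$. Then $\ETIM_{A[x_1,x_2]}$ is undecidable, and so is isomorphism of finitely generated modules over $A[x_1,\dots,x_4]$.
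\end{mainthm}

\begin{proof}[Proof overview]
If we homogenize the congruences and drop the determinant conditions, then their solutions form a module $I_d$ over the algebra $I_0$. This module is free of rank one iff it contains an invertible tuple. Two commuting nilpotent operators suffice to encode the action of $I_0$.
\end{proof}

\subsection{Metabelian groups}

\begin{mainthm}[Theorem~\ref{thm:groups}]
There is a finitely presented metabelian group $\Gamma_0$ such that it is undecidable whether a given finitely presented metabelian group is isomorphic to $\Gamma_0$.
\end{mainthm}

\begin{proof}[Proof overview]
We build the modules over a ring that is generated by six units and take the semidirect product with $\Z^6$. An extra summand forces every isomorphism to induce the identity on $\Z^6$. Finite presentability follows from Theorem~\ref{thm:BS}.
\end{proof}

\section{Linear equations with restricted unknowns}\label{sec:linear}

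Let $Q$ be a finite set, and let $\ell_1,\dots,\ell_r\in\Z[x_1,x_2]^Q$ be vectors, where each index $j$ has a \emph{type} in $\{0,1,2\}$. We consider the system
\begin{equation}\label{eq:lin}
  g_1\ell_1+\dots+g_r\ell_r=d .
\end{equation}

\begin{definition}
A \emph{restricted solution} of \eqref{eq:lin} over a commutative ring $S$ is a solution in $S[x_1,x_2]$ such that $g_j\in S[x_i]$ whenever $j$ has type $i\in\{1,2\}$.
\end{definition}

\begin{lemma}\label{lem:lin}
There are such vectors $\ell_1,\dots,\ell_r$ and a computable map $c\mapsto d(c)\in\Z[x_1,x_2]^Q$ with the following properties.
\begin{enumerate}
\item Some subfamily $(\ell_j)_{j\in J}$ is a basis of $\Z[x_1,x_2]^Q$.
\item If $c$ halts, then \eqref{eq:lin} with $d=d(c)$ has a restricted solution over $\Z$.
\item If \eqref{eq:lin} with $d=d(c)$ has a restricted solution over some ring $S\ne0$, then $c$ halts.
\end{enumerate}
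\end{lemma}

\begin{proof}
We first pad the machine. For every original state $p$, we add a state $p^+$ with instruction $\inc(1,p^-)$ and a state $p^-$ with instruction $\dec(1,p,q_H)$. In the original instructions, we replace every jump to $p$ by a jump to $p^+$. This does not change which of the original configurations halt.

Let $Q$ be the new set of states and $(e_q)_{q\in Q}$ the standard basis. We put $d(q,a_1,a_2)=x_1^{a_1}x_2^{a_2}e_q$. Each state $q$ contributes the following vectors $\ell_j$:
\[
\begin{array}{lll}
q=q_H: & e_q \ \text{ of type } 0,\\
\inc(i,q'): & e_q-x_ie_{q'} \ \text{ of type } 0,\\
\dec(i,q',q''): & x_ie_q-e_{q'} \ \text{ of type } 0, & e_q-e_{q''} \ \text{ of type } 3-i .
\end{array}
\]
Order the states as follows: first the original states other than $q_H$, then the $p^+$, then the $p^-$, and finally $q_H$. If we omit the vectors $x_ie_q-e_{q'}$, then the remaining ones form a unitriangular matrix. This proves the first claim.

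Now multiply each $\ell_j$ by all monomials that its type permits. We obtain exactly the vectors $d(c')$, where $c'$ has state $q_H$, and the vectors $d(c')-d(c'')$, where $c''$ is the successor of $c'$. If $c$ halts, then summing along its computation gives $d(c)$. This proves the second claim.

For the third claim, note that the vectors $d(c')$ form a basis of $S[x_1,x_2]^Q$ over $S$. Let $\psi$ be the $S$-linear form with $\psi(d(c'))=0$ if $c'$ halts and $\psi(d(c'))=1$ otherwise. It vanishes on all the permitted multiples above. A restricted solution therefore gives $\psi(d(c))=0$.
\end{proof}

\section{A gadget from matrices of determinant one}\label{sec:gadget}

\subsection{The base ring}

Let $A$ be a Noetherian domain and $\pi\in A$ a nonzero prime element. A bar over $A$ or an $A$-algebra denotes reduction modulo $\pi$. With indeterminates $\xi_1,\xi_2$, we consider two settings:
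\[
\text{the \emph{polynomial} case: } \Theta_i=\{\xi_i\},\qquad
\text{the \emph{punctured} case: } \Theta_i=\Big\{\xi_i,\ \frac1{\xi_i},\ \frac1{1+\xi_i}\Big\}.
\]
In both cases, we put
\[
P_i=A[\Theta_i],\qquad x_i=\sum_{t\in\Theta_i}t,\qquad B=P_1\otimes_AP_2 .
\]
The rings $P_i$ and $B$ are Noetherian domains in which $\pi$ is prime. We will use the polynomial case for modules and the punctured case for varieties and groups.

\begin{lemma}\label{lem:base}
\leavevmode
\begin{enumerate}
\item Every integer polynomial in $x_i$ can be written as $\sum_{t\in\Theta_i}f_t(t)$ with integer polynomials $f_t$.
\item $A[x_i]$ is a polynomial ring, and $P_i$ is a free module over it with a basis that contains $1$.
\item For each $t\in\Theta_i$, the fraction field of $\bar P_i$ is the rational function field $F(t)$, where $F$ is the fraction field of $\bar A$.
\end{enumerate}
\end{lemma}

\begin{proof}
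The polynomial case and the third claim are clear. In the punctured case, we drop the index $i$. The first claim is partial fraction decomposition, which works over $\Z$ because $(1+\xi)-\xi=1$. For the second claim, let $x$ be an indeterminate and consider
\[
A[x,\xi]/\big(\xi^3+\xi^2+2\xi+1-x\,\xi(1+\xi)\big).
\]
This ring is free over $A[x]$ with basis $1,\xi,\xi^2$. The relation takes the value $1$ at $\xi=0$ and the value $-1$ at $\xi=-1$, so $\xi$ and $1+\xi$ are units. The relation then just says that $x=\xi+1/\xi+1/(1+\xi)$. Hence the ring is $P_i$.
\end{proof}

\subsection{Representing unknowns}

Let $t\in\Theta_i$. The ring $L=B[\omega]/(\omega^2-t\omega+1)$ has a $B$-linear involution given by $\omega^*=t-\omega=\omega^{-1}$. We put $D=\pi(t+\pi)$, and for $a,b\in L$ we write
\[
[a,b]=\begin{pmatrix} a & b\\ Db^* & a^*\end{pmatrix}.
\]
Then
\begin{equation}\label{eq:mult}
[a,b]\,[a',b']=[aa'+Db\,b'^*,\ ab'+b\,a'^*],\qquad \det[a,b]=aa^*-Dbb^*\in B,
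\end{equation}
and the adjugate of $[a,b]$ is $[a^*,-b]$. Our gadget is
\[
\Lambda(t)=\big\{[u+\pi\beta\omega,\ g+\gamma\omega] \ :\ u,\beta,g,\gamma\in B\big\}.
\]
Since $\pi$ divides $D$, the formulas \eqref{eq:mult} show that $\Lambda(t)$ is a $B$-algebra, and that
\[
\rho:\Lambda(t)\to\bar B[\eps]/(\eps^2),\qquad [u+\pi\beta\omega,\ g+\gamma\omega]\mapsto u+g\eps
\]
is a homomorphism of algebras. They also give $\det\lambda\equiv u^2\pmod\pi$. The algebra is closed under adjugates, so $\lambda$ is a unit iff $\det\lambda$ is a unit of $B$. The value stored in a unit $\lambda$ is its \emph{slope} $\slope(\lambda)=g/u\in\bar B$. Since $\rho$ is a homomorphism, we have $\slope(\lambda\lambda')=\slope(\lambda)+\slope(\lambda')$. We call $\lambda$ \emph{special} if $\det\lambda=1$ and $u\equiv1\pmod\pi$. The special elements form a group.

The next two lemmas show that the gadget can store every integer polynomial in $t$, but nothing that involves the other variable.

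\begin{lemma}\label{lem:many}
For every integer polynomial $f$, there is a special element of $\Lambda(t)$ with slope $f(t)$.
\end{lemma}

\begin{proof}
For $m\ge0$, the matrix $\lambda_m=[1+\pi\omega,\omega^m]$ has determinant $1+\pi t+\pi^2-D=1$, so it is special. Write $\omega^m=p_m(t)+p'_m(t)\omega$. Then $\slope(\lambda_m)=p_m(t)$. We have $p_0=1$, $p_1=0$, and $p_{m+1}=tp_m-p_{m-1}$. So $-p_{m+2}$ is a monic integer polynomial of degree $m$, and $f$ is an integer combination of the $p_m$. The corresponding product of powers of the $\lambda_m$ has slope $f(t)$.
\end{proof}

\begin{lemma}\label{lem:few}
If $t\in\Theta_i$, then the slope of every unit of $\Lambda(t)$ lies in $\bar P_i$.
\end{lemma}

\begin{proof}
Let $\Lambda^\circ\subseteq\Lambda(t)$ be the set of elements with $u,\beta,g,\gamma\in P_i$, and let $L^\circ=P_i\oplus P_i\omega$. We first show that
\begin{equation}\label{eq:aniso}
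\det\mu\ne0\quad\text{for all nonzero }\mu\in\Lambda^\circ .
\end{equation}
The polynomial $\omega^2-t\omega+1$ has no root in $F(t)$: a root would be a unit of $F[t]$, hence a constant, and then $t$ would be constant. By Lemma~\ref{lem:base}(3), $L^\circ/\pi L^\circ$ is therefore a domain. Let $\nu$ be the $\pi$-adic valuation of $P_i$. A nonzero $a\in L^\circ$ has the form $\pi^ea_0$ with $a_0\notin\pi L^\circ$. Then $a_0a_0^*\notin\pi L^\circ$, so $\nu(aa^*)=2e$ is even. Since $\nu(D)=1$, the number $\nu(Dbb^*)$ is odd for every nonzero $b\in L^\circ$. Thus $aa^*=Dbb^*$ forces $a=b=0$, which proves \eqref{eq:aniso}.

Now let $\lambda$ be a unit of $\Lambda(t)$, and write $\xi=\xi_{3-i}$. In the polynomial case, $\lambda\in\Lambda^\circ[\xi]$, and $\det\lambda$ is a unit of $P_i[\xi]$, so it has degree $0$ in $\xi$. In the punctured case, we multiply $\lambda$ by integer powers of $\xi$ and $1+\xi$, which does not change its slope, to achieve that $\lambda\in\Lambda^\circ[\xi]$ and that $\lambda$ vanishes neither at $\xi=0$ nor at $\xi=-1$. The polynomial $\det\lambda\in P_i[\xi]$ divides a power of $\xi(1+\xi)$, and by \eqref{eq:aniso} it vanishes at neither point. So again it has degree $0$.

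Applying \eqref{eq:aniso} to the leading coefficient of $\lambda$ gives $\deg_\xi\det\lambda=2\deg_\xi\lambda$. Hence $\lambda\in\Lambda^\circ$. By Lemma~\ref{lem:base}(2), there is a $P_i$-linear projection $B\to P_i$, so $\det\lambda$ is invertible already in $P_i$. As $u^2\equiv\det\lambda$, the element $u$ is invertible in $\bar P_i$, and $g/u\in\bar P_i$.
\end{proof}

Unknowns of type $0$ are unrestricted, and we store them in the algebra $B[\eps]/(\eps^2)$. We view $u+g\eps$ as the matrix $\left(\begin{smallmatrix}u&g\\0&u\end{smallmatrix}\right)$, which has determinant $u^2$ and adjugate $u-g\eps$. Here $\rho$ is reduction modulo $\pi$, and slopes are defined as before. The \emph{special} elements are those of the form $1+g\eps$.

\subsection{Representing the equations}

Take the system of Lemma~\ref{lem:lin}. We replace each vector of type $i\in\{1,2\}$ by $|\Theta_i|$ copies of the same type, labeled by the elements of $\Theta_i$. This preserves all claims of the lemma. We again write $\ell_1,\dots,\ell_r$ for the resulting list, and $t_j$ for the label of $j$. Let $\Lambda_j=B[\eps]/(\eps^2)$ if $j$ has type $0$, let $\Lambda_j=\Lambda(t_j)$ otherwise, and let $\Lambda=\Lambda_1\times\dots\times\Lambda_r$. We write $u_j,g_j$ and, where present, $\beta_j,\gamma_j$ for the coordinates of the $j$-th component of $\lambda\in\Lambda$. A tuple is \emph{special} if all its components are. For $d\in\Z[x_1,x_2]^Q$, define
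\[
I_d=\Big\{\lambda\in\Lambda\ :\ u_1\equiv\dots\equiv u_r\ \text{ and }\ \sum_jg_j\ell_j\equiv u_1d \pmod\pi\Big\}.
\]
We have $(u+g\eps)(u'+g'\eps)=uu'+(ug'+u'g)\eps$ and $(u+g\eps)^{-1}=u^{-1}-u^{-2}g\eps$. Therefore
\begin{equation}\label{eq:coset}
I_d\,I_{d'}\subseteq I_{d+d'},\qquad\text{and}\qquad \lambda^{-1}\in I_{-d}\ \text{ for all }\lambda\in I_d\cap\Lambda^\times .
\end{equation}

\begin{proposition}\label{prop:main}
For $d=d(c)$, the following are equivalent:
\begin{enumerate}
\item $c$ halts.
\item $I_d$ contains a special tuple.
\item $I_d$ contains a unit of $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $c$ halts, then the original system has a restricted solution over $\Z$. By Lemma~\ref{lem:base}(1), we can distribute the value of each unknown of type $1$ or $2$ among its copies so that copy $j$ receives an integer polynomial in $t_j$. By Lemma~\ref{lem:many}, all these values are slopes of special elements. For type $0$, the same holds trivially. We obtain a special tuple in $I_d$. Every special tuple is a unit.

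Finally, let $\lambda\in I_d$ be a unit. Dividing by $u_1$ gives $\sum_j\slope(\lambda_j)\ell_j=d$ in $\bar B^Q$. By Lemma~\ref{lem:few}, $\slope(\lambda_j)\in\bar P_i$ whenever $j$ has type $i\in\{1,2\}$. Lemma~\ref{lem:base}(2) provides $\bar A[x_i]$-linear projections $\bar P_i\to\bar A[x_i]$. Their tensor product is an $\bar A[x_1,x_2]$-linear projection $\bar B\to\bar A[x_1,x_2]$ that maps $\bar P_i$ to $\bar A[x_i]$. Applying it to the slopes gives a restricted solution over $\bar A$. By Lemma~\ref{lem:lin}, $c$ halts.
\end{proof}

\section{Undecidability of isomorphism for varieties and rings}

Let $k$ be a field or $k=\Z$. We use the punctured case with $A=k[s,1/(1+s)]$ and $\pi=s$. Thus
\[
B=k[s,\xi_1,\xi_2]\Big[\frac{1}{(1+s)\,\xi_1(1+\xi_1)\,\xi_2(1+\xi_2)}\Big].
\]
Let $K$ be the fraction field of $B$. Note that $K$ is generated as a field by the units of $B$.

We now write down equations for the special tuples in $I_d$. Substituting $u=1+\pi\alpha$ into an element $\lambda$ of $\Lambda(t)$ gives $\det\lambda=1+\pi\Phi_t$, where
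\[
\Phi_t(\alpha,\beta,g,\gamma)=2\alpha+t\beta+\pi(\alpha^2+t\alpha\beta+\beta^2)-(t+\pi)(g^2+tg\gamma+\gamma^2).
\]

\begin{definition}
$R_d$ is the commutative $B$-algebra generated by $g_j$ for all $j$, by $\alpha_j,\beta_j,\gamma_j$ for all $j$ of type $1$ or $2$, and by $h=(h_q)_{q\in Q}$, subject to the relations
\begin{align}
\Phi_{t_j}(\alpha_j,\beta_j,g_j,\gamma_j)&=0\qquad\text{for all $j$ of type $1$ or $2$},\label{eq:quadric}\\
\textstyle\sum_j g_j\ell_j-\pi h-d&=0.\label{eq:link}
\end{align}
\end{definition}

This gives a finite presentation of $R_d$ over $k$. It has integer coefficients, does not depend on $k$, and is computable from $d$.

\begin{lemma}\label{lem:smooth}
$R_d$ is smooth and faithfully flat over $B$.
\end{lemma}

\begin{proof}
We check the conditions of Proposition~\ref{prop:ca}. Let $B\to\kappa$ be a homomorphism to an algebraically closed field. Every $t_j$ is a unit of $B$, so it is nonzero in $\kappa$.

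Suppose that $\pi=0$ in $\kappa$. The equations \eqref{eq:link} have independent gradients, since the $\ell_j$ span $\kappa^Q$ by Lemma~\ref{lem:lin}(1). The variable $\beta_j$ occurs only in the $j$-th equation \eqref{eq:quadric}, and there only in the term $t_j\beta_j$. So the Jacobian has full row rank. To find a zero, we solve \eqref{eq:link} for the $g_j$ and then \eqref{eq:quadric} for the $\beta_j$.

Suppose that $\pi\ne0$ in $\kappa$. Then $\alpha,\beta,g,\gamma$ are affine coordinates on the space of all matrices $[a,b]$ with $a,b\in L\otimes_B\kappa$, and $\Phi_t=0$ means $\det\lambda=1$. At such a point, we have $\det([1+e\omega,0]\,\lambda)=1+te+e^2$, whose derivative at $e=0$ is $t\neq0$. So the equations \eqref{eq:quadric} have nonzero gradients. They involve disjoint sets of variables and do not involve $h$, while the derivative of \eqref{eq:link} with respect to $h$ is $-\pi$ times the identity. Again the Jacobian has full row rank. Setting $h=-d/\pi$ and all other variables to $0$ gives a zero.
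\end{proof}

The next lemma recovers $B$ from the abstract ring $R_d$.

\begin{lemma}\label{lem:recover}
$R_d$ is a domain. The subfield of its fraction field generated by $R_d^\times$ is $K$, and $R_d\cap K=B$.
\end{lemma}

\begin{proof}
Let $K'$ be an algebraic closure of $K$. By flatness, $R_d\subseteq R_d\otimes_BK\subseteq R_d\otimes_BK'$. Over $K$, the equations \eqref{eq:link} merely eliminate $h$. Since $t^2\neq4$, we have $L\otimes_BK'\cong K'\times K'$, and the involution swaps the factors. After projecting to the first factor, the four entries of $[a,b]$ are therefore independent coordinates. So each equation \eqref{eq:quadric} defines a copy of $\SL_2$ over $K'$, and $R_d\otimes_BK'$ is the coordinate ring of a product of copies of $\SL_2$ and of the affine line. In particular, $R_d$ is a domain.

Since $\SL_2(K')$ is generated by elementary matrices, any two points of this product lie in the image of a morphism from the affine line. Hence every invertible function on it is constant. It follows that $R_d^\times\subseteq K'\cap(R_d\otimes_BK)=K$. On the other hand, $R_d^\times$ contains $B^\times$, which generates $K$.

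Finally, if $a/b\in R_d$ with $a,b\in B$, then $a\in bR_d\cap B=bB$ by faithful flatness.
\end{proof}

\begin{theorem}\label{thm:var}
Let $k$ be a field or $\Z$, and let $d=d(c)$. If $c$ halts, then $R_d\cong R_0$ as $k$-algebras. If $c$ does not halt, then $R_d$ and $R_0$ are not even isomorphic as rings.
\end{theorem}

\begin{proof}
Consider the category of commutative $B$-algebras $S$ in which $\pi$ is not a zero divisor. It contains $B$, and by flatness it contains $R_0$ and $R_d$. We define special tuples in $\Lambda\otimes_BS$ as before. They form a group, on which each $g_j$ is additive modulo $\pi$. Let $V_d(S)$ be the set of special tuples with $\sum_jg_j\ell_j\equiv d\pmod\pi$. Such a tuple determines the elements $\alpha_j=(u_j-1)/\pi$ and $h$ uniquely, and $\det\lambda_j=1$ is equivalent to \eqref{eq:quadric}. So $V_d(S)$ is naturally identified with the set of $B$-algebra homomorphisms $R_d\to S$. Moreover, $V_d(B)$ is the set of special tuples in $I_d$.

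If $c$ halts, then there is some $\mu\in V_d(B)$ by Proposition~\ref{prop:main}. The map $\lambda\mapsto\lambda\mu$ is a bijection $V_0(S)\to V_d(S)$ that is natural in $S$. By the Yoneda lemma, $R_d\cong R_0$ as $B$-algebras.

Conversely, let $\varphi:R_0\to R_d$ be a ring isomorphism. By Lemma~\ref{lem:recover}, it restricts to an automorphism $\theta$ of $B$. Setting all generators to $0$ defines a $B$-algebra homomorphism $\eta:R_0\to B$. Then $\theta\circ\eta\circ\varphi^{-1}:R_d\to B$ is a ring homomorphism that is the identity on $B$. Hence $V_d(B)\ne\emptyset$, and $c$ halts by Proposition~\ref{prop:main}.
\end{proof}

\begin{corollary}\label{cor:var}
Isomorphism to a fixed object is undecidable for smooth affine rational varieties over any field, and for finitely generated domains that are smooth over $\Z$.
\end{corollary}

\begin{proof}
Since $B$ is smooth over $k$, so is $R_d$. If $k$ is a field, then Lemma~\ref{lem:recover}, applied to its algebraic closure, shows that $V_d=\operatorname{Spec}R_d$ is geometrically integral. The generic fiber over $B$ is a product of affine lines and of nondegenerate quadrics with a $K$-point, so it is rational over $K$. As $K=k(s,\xi_1,\xi_2)$, the variety $V_d$ is rational over $k$. Now apply Theorems~\ref{thm:minsky} and~\ref{thm:var}.
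\end{proof}

In particular, no computable function of the input bounds the degrees needed to write down an isomorphism and its inverse over $\overline{\Q}$. Such a bound would reduce the problem to the solvability of a finite polynomial system in the coefficients.

\section{Undecidability of isomorphism for modules}\label{sec:modules}

We return to general $A$ and $\pi$, in either the polynomial or the punctured case. By \eqref{eq:coset}, $E=I_0$ is a $B$-subalgebra of $\Lambda$, and every $I_d$ is a left $E$-module.

\begin{lemma}\label{lem:free}
$I_d\cong E$ as $E$-modules iff $I_d$ contains a unit of $\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:coset}, right multiplication by a unit in $I_d$ is an isomorphism $E\to I_d$. Conversely, suppose that $I_d=E\lambda$. Then the left ideal $\Lambda\lambda$ contains $I_d$, and in particular it contains $\pi\Lambda$. By Lemma~\ref{lem:lin}(1), there is some $\mu\in I_d$ with $u_j=1$ for all $j$. Multiplying $\mu$ by its componentwise adjugate gives an element of $\Lambda\lambda$ that lies in $1+\pi\Lambda$. Hence $1\in\Lambda\lambda$. So every $\det\lambda_j$ is a unit, and $\lambda$ is a unit.
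\end{proof}

Next we translate this into matrices. Let $n$ be the rank of the free $B$-module $\Lambda$. By Lemma~\ref{lem:lin}(1), the following linear forms are a coordinate system on $\Lambda$:
\begin{itemize}
\item the differences $u_j-u_1$ for $j\ge2$, and the entries of $\sum_jg_j\ell_j-u_1d$;
\item $u_1$, the $g_j$ with $j\notin J$, and all $\beta_j$ and $\gamma_j$.
\end{itemize}
A tuple lies in $I_d$ iff the coordinates of the first kind are divisible by $\pi$. So we get a $B$-basis of $I_d$ by taking the dual basis and multiplying the vectors of the first kind by $\pi$. Let $b_1,\dots,b_n$ be this basis for $E$. Let $U_m(d)\in B^{n\times n}$ be the matrix of left multiplication by $b_m$ in the basis of $I_d$. These matrices are computable from $d$: we compute them for $A=\Z[\pi]$ with an indeterminate $\pi$ and then specialize.

To pass to a commutative ring, we use two commuting nilpotent operators, an idea that goes back to Gelfand and Ponomarev \cite{GP69}. Let $C=B[y,z]/(y,z)^{n+1}$, and let $M_d$ be the quotient of $C^n$ by the relations
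\begin{equation}\label{eq:Md}
y^mz^{n-m}f=z^n\,U_m(d)f\qquad(1\le m\le n),
\end{equation}
where $f$ runs through the standard basis of $B^n$. This module is graded by the degree in $y,z$. It agrees with $C^n$ in degrees below $n$, and its part of degree $n$ is $z^nB^n\cong B^n$. In particular, $M_d$ is free over $B$.

\begin{theorem}\label{thm:mod}
For $d=d(c)$, the following are equivalent:
\begin{enumerate}
\item $c$ halts.
\item There is an $X\in\GL_n(B)$ with $U_m(d)X=XU_m(0)$ for $1\le m\le n$.
\item $M_d\cong M_0$ as $B[y,z]$-modules.
\end{enumerate}
\end{theorem}

\begin{proof}
The second statement says that $I_d\cong E$ as $E$-modules. By Lemma~\ref{lem:free} and Proposition~\ref{prop:main}, it is equivalent to the first. A matrix $X$ as in the second statement maps the submodule of relations of $M_0$ onto that of $M_d$, so it induces an isomorphism.

Conversely, an isomorphism $M_0\to M_d$ induces a matrix $X\in\GL_n(B)$ on the quotients $M/(y,z)M=B^n$, and a matrix $X'$ on the submodules $(y,z)^nM=z^nB^n$. Every monomial of degree $n$ defines a map from the quotient to the submodule, and the isomorphism commutes with these maps. For $z^n$, this gives $X'=X$. For $y^mz^{n-m}$, it gives $U_m(d)X=X'U_m(0)$.
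\end{proof}

In the polynomial case, $B=A[x_1,x_2]$. Taking $(A,\pi)=(\Z,2)$ or $(A,\pi)=(k[s],s)$, we obtain the following.

\begin{corollary}\label{cor:mod}
Let $A=\Z$, or let $A=k[s]$ for a field $k$. Then $\ETIM_{A[x_1,x_2]}$ is undecidable, even for one unknown matrix of fixed size. Isomorphism to a fixed module is undecidable for finitely generated modules over $A[x_1,x_2,y,z]$.
\end{corollary}

\section{Undecidability of isomorphism for metabelian groups}

We use the punctured case with $A=\Z$ and $\pi=2$, and we take $C$ and $M_d$ from Section~\ref{sec:modules}. Inverting both $\xi_i$ and $1+\xi_i$ in order to get a finite presentation is Baumslag's device \cite{Bau72}.

Let $T$ be the free abelian group on $\tau_1,\dots,\tau_6$. We map these generators to the units
\[
\xi_1,\quad 1+\xi_1,\quad \xi_2,\quad 1+\xi_2,\quad 1+y,\quad 1+z
\]
of $C$. This defines a surjective ring homomorphism $\Z T\to C$. Let $p_1,\dots,p_6$ be the first six primes, and let $W=\Z[1/(p_1\cdots p_6)]$, on which $\tau_i$ acts as multiplication by $p_i$. The $\Z T$-module $W$ is generated by $1$, and only the identity of $T$ fixes $1$. We define the metabelian groups
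\[
\Gamma_d=(M_d\oplus W)\rtimes T .
\]

\begin{lemma}\label{lem:fp}
$\Gamma_d$ has a finite presentation that is computable from $d$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:BS} to $\Gamma=(C^n\oplus W)\rtimes T$. Let $v:T\to\mathbb{R}$ be nonzero. The module $C^n$ is annihilated by
\[
\tau_2-\tau_1-1,\qquad \tau_4-\tau_3-1,\qquad (\tau_5-1)^{n+1},\qquad (\tau_6-1)^{n+1}.
\]
On the terms of one of these elements, $v$ is not constant. Then its minimum or its maximum is attained at a single term, and this term has coefficient $\pm1$. So $C^n$ is $v$-finite or $(-v)$-finite.

The module $W$ is annihilated by $\tau_i-p_i$, so it is $v$-finite if some $v(\tau_i)$ is negative. For $i\ne j$, it is also annihilated by $1-a\tau_i-b\tau_j$, where $ap_i+bp_j=1$. So it is $v$-finite if two of the $v(\tau_i)$ are positive. Thus, if at least two of the $v(\tau_i)$ are nonzero, then $W$ is both $v$-finite and $(-v)$-finite, and one of the signs works for $C^n\oplus W$. Otherwise, after replacing $v$ by $-v$ if necessary, one $v(\tau_i)$ is negative and the others are zero. Then the annihilators above show that both $C^n$ and $W$ are $v$-finite.

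Hence $\Gamma$ is finitely presented. It does not depend on $d$, so we may fix a finite presentation whose generators are the $\tau_i$, the standard basis of $C^n$, and $1\in W$. We obtain $\Gamma_d$ by adding the $n^2$ relations \eqref{eq:Md}. These are explicit $\Z T$-linear relations among the basis vectors, and so they can be written effectively as words.
\end{proof}

\begin{theorem}\label{thm:groups}
$\Gamma_{d(c)}\cong\Gamma_0$ iff $c$ halts. In particular, isomorphism to $\Gamma_0$ is undecidable for finitely presented metabelian groups.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:mod} and Lemma~\ref{lem:fp}, it suffices to show that $\Gamma_d\cong\Gamma_0$ iff $M_d\cong M_0$. An isomorphism of the modules clearly gives one of the groups. Conversely, let $\varphi:\Gamma_0\to\Gamma_d$ be an isomorphism.

The commutator subgroup of $\Gamma_d$ lies in $M_d\oplus W$ and contains $(\tau_1-1)\cdot1=1\in W$. Its centralizer is therefore exactly $M_d\oplus W$. So $\varphi$ maps $M_0\oplus W$ onto $M_d\oplus W$, and it induces an automorphism $\theta$ of $T$ with $\varphi(\tau w)=\theta(\tau)\varphi(w)$ for all $w\in M_0\oplus W$.

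The module $M_d$ is free over $B$, and $B$ has infinite rank as an abelian group. Hence $W$ consists precisely of those elements of $M_d\oplus W$ whose $T$-orbit spans an abelian group of finite rank. It follows that $\varphi(W)=W$. An additive automorphism of $W\subseteq\Q$ is multiplication by a rational number, so it commutes with $T$. Thus $\tau$ and $\theta(\tau)$ act on $W$ in the same way, and $\theta$ is the identity. Passing to the quotients by $W$, we get $M_0\cong M_d$ as $\Z T$-modules, and therefore as $C$-modules.
\end{proof}

\section{Conclusions}

We showed that a determinant condition can restrict the variables on which a polynomial depends while keeping the solution set a coset. This makes isomorphism undecidable for smooth affine varieties, commutative rings, modules over polynomial rings, and finitely presented metabelian groups. Our varieties have a fixed dimension, which depends on the size of Minsky's machine. What is the smallest dimension in which the problem is undecidable? The proof relies on regular functions of unbounded degree, and all our varieties are birational to each other. It therefore does not apply to isomorphism of projective varieties or to birational equivalence. Are these two problems undecidable as well? Finally, $\ETIM_\Z$ is decidable by \cite{GS80}, and $\ETIM_{\Z[x_1,x_2]}$ is not. What happens over $\Z[x]$?

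\end{document}
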